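# The Γ-limit of the Ginzburg–Landau energy with unbounded vorticity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldo, Jerrard, Orlandi and Soner computed the Γ-limit of the three-dimensional Ginzburg–Landau energy at the scales $|\log\varepsilon|\ll g_\varepsilon\ll\varepsilon^{-2}$. They left dimensions $n\ge4$ open and conjectured that the vorticity is then measured by its mass norm. We prove this conjecture. It is the zero-field case of a Γ-convergence theorem for the magnetic functional, which holds in every dimension, for every locally square-integrable applied field, and for all intensities $1\ll N\ll\varepsilon^{-2}$. The lower bound comes from averaging winding numbers over circles. The recovery sequences are truncated Gaussian random fields.

## 1. Introduction

### 1.1 Setting

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. Let $W:\mathbb C\to[0,\infty)$ be continuous and vanish exactly on the unit circle. As in [BJOS], assume that for some $q\ge2$
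$$\liminf_{|z|\to\infty}\frac{W(z)}{|z|^q}>0,\qquad \liminf_{|z|\to1}\frac{W(z)}{(1-|z|)^2}>0 .$$
It follows that
$$W(z)\ge c\big(|1-|z||^2+|1-|z||^q\big).\tag{1.1}$$
For $u\in H^1(\Omega;\mathbb C)$ put
$$E_\varepsilon(u)=\int_\Omega\frac12|du|^2+\frac{W(u)}{\varepsilon^2},\qquad ju=\operatorname{Im}(\bar u\,du),\qquad Ju=\tfrac12\,d(ju).$$
Throughout, $\varepsilon\to0$ along a sequence. Quotients such as $ju/|u|$ are set to $0$ where $u=0$.

In a suitable orthonormal basis $(\tau_k)$, with dual basis $(\tau^k)$, a 2-covector $G$ has the normal form
$$G=\sum_{k=1}^{\lfloor n/2\rfloor}\sigma_k\,\tau^{2k-1}\wedge\tau^{2k},\qquad \sigma_k\ge0.\tag{1.2}$$
Its *comass* is $\max_k\sigma_k$. Its *mass*, the dual norm [Fe, 1.8.1], is
$$|G|_*=\sum_k\sigma_k .$$
For $n\le3$ both equal the Euclidean norm $|G|$.

If $J$ is a finite measure on $\Omega$ with values in 2-covectors, we write $|J|_*$ for its total variation with respect to the mass norm, and $\mathbf M(J)=|J|_*(\Omega)$. We call $J$ *exact* if $J=dw$ for a 1-form $w$ whose coefficients are finite measures.

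For $0<\gamma\le1$, let $Y_\gamma$ be the dual of the space of $\gamma$-Hölder forms on $\mathbb R^n$ that vanish outside $\Omega$. By Morrey's inequality, norm convergence in every $Y_\gamma$ implies norm convergence in $W^{-1,p}(\Omega)$ for all $p<n/(n-1)$.

### 1.2 Previous results

At the scale $g_\varepsilon=|\log\varepsilon|$, the Γ-limit of $E_\varepsilon/g_\varepsilon$ is known in all dimensions, by Jerrard–Soner [JS1] and Alberti–Baldo–Orlandi [ABO]. For $|\log\varepsilon|\ll g_\varepsilon\ll\varepsilon^{-2}$, it was found by Jerrard–Soner [JS2] for $n=2$ (see also [SS3]) and by Baldo–Jerrard–Orlandi–Soner [BJOS, Theorem 2] for $n=3$.

For $n\ge4$, [BJOS] proves compactness and a lower bound with the comass. Such bounds also follow from the product estimate of Sandier–Serfaty [SS2]. Remark 8 of [BJOS] states that the Γ-limit is open for $n\ge4$ and $g_\varepsilon\gg|\log\varepsilon|$, and conjectures that the mass is the correct norm. Later refinements, such as [Ro, RSS], are three-dimensional.

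For the magnetic functional with applied field of intensity $N$, [BJOS, Theorem 4] treats $n=3$ and $N=|\log\varepsilon|$. For $|\log\varepsilon|\ll N\ll\varepsilon^{-2}$ and a *constant* field, the leading order of the minimal energy is due to Sandier–Serfaty [SS1] for $n=2$ and to Kachmar [Ka] for $n=3$. Attar [At] treated smooth, nondegenerately vanishing fields for $n=2$ and $\varepsilon^{-4/3}\lesssim N\ll\varepsilon^{-2}$.

### 1.3 New results

The three regimes of [BJOS], and their constraints, are:

| Regime | Scale | Constraint |
|---|---|---|
| $(S_1)$ | $\lvert\log\varepsilon\rvert\ll g_\varepsilon\ll\lvert\log\varepsilon\rvert^2$ | $dv=0$ |
| $(S_2)$ | $g_\varepsilon=\lvert\log\varepsilon\rvert^2$ | $dv=2J$ |
| $(S_3)$ | $\lvert\log\varepsilon\rvert^2\ll g_\varepsilon\ll\varepsilon^{-2}$ | $J=0$ |

Let $\mathcal A_k$ be the set of pairs $(J,v)$, with $J$ exact and $v\in L^2(\Omega;\Lambda^1)$, that satisfy the constraint of $(S_k)$.

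**Theorem 1 (the mass conjecture).** *Let $n\ge2$ and let $g_\varepsilon$ satisfy $(S_k)$.*

*(i) If $E_\varepsilon(u_\varepsilon)\le Kg_\varepsilon$, then there is $(J,v)\in\mathcal A_k$ such that, along a subsequence,*
$$\begin{gathered}|u_\varepsilon|\to1\text{ in }L^q,\qquad \frac{ju_\varepsilon}{|u_\varepsilon|\sqrt{g_\varepsilon}}\rightharpoonup v\text{ in }L^2,\qquad \frac{ju_\varepsilon}{\sqrt{g_\varepsilon}}\rightharpoonup v\text{ in }L^{\frac{2q}{q+2}},\\ \frac{|\log\varepsilon|}{g_\varepsilon}Ju_\varepsilon\to J\text{ in every }Y_\gamma,\end{gathered}\tag{1.3}$$
*and*
$$\liminf\frac{E_\varepsilon(u_\varepsilon)}{g_\varepsilon}\ge\mathbf M(J)+\frac12\|v\|_{L^2(\Omega)}^2 .$$

*(ii) For every $(J,v)\in\mathcal A_k$ there are $u_\varepsilon\in H^1(\Omega;\mathbb C)$ with $|u_\varepsilon|\le1$ that satisfy (1.3) and*
$$\lim\frac{E_\varepsilon(u_\varepsilon)}{g_\varepsilon}=\mathbf M(J)+\frac12\|v\|_{L^2(\Omega)}^2 .$$

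For example, the vorticity $dx^1\wedge dx^2+dx^3\wedge dx^4$ costs exactly $2|\Omega|$, which is twice the comass bound.

We deduce Theorem 1 from a more general result. Fix $A\in H^1_{\rm loc}(\mathbb R^n;\Lambda^1)$ and let $B=dA$. Let $N=N_\varepsilon$ satisfy
$$1\ll N\ll\varepsilon^{-2},\qquad L:=\log\frac1{\varepsilon\sqrt N},\qquad \frac NL\to\lambda\in[0,\infty],\tag{1.4}$$
and put $g=NL$. For $u\in H^1(\Omega;\mathbb C)$ and a real 1-form $a\in H^1_{\rm loc}(\mathbb R^n)$, define
$$d_au=du-iau,\qquad e_\varepsilon(u,a)=\frac12|d_au|^2+\frac{W(u)}{\varepsilon^2},$$
$$F_\varepsilon(u,a)=\int_\Omega e_\varepsilon(u,a)+\frac12\int_{\mathbb R^n}|da-NB|^2 .$$
When the energy is finite, put $j_au=\operatorname{Im}(\bar u\,d_au)\in L^1$ and $J_au=\frac12d(j_au+a)$.

To a sequence $(u_\varepsilon,a_\varepsilon)$ we associate
$$J_\varepsilon=\frac{J_{a_\varepsilon}u_\varepsilon}{N},\qquad v_\varepsilon=\frac{j_{a_\varepsilon}u_\varepsilon}{|u_\varepsilon|\sqrt g},\qquad h_\varepsilon=\frac{da_\varepsilon-NB}{\sqrt g}.$$
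We write $(u_\varepsilon,a_\varepsilon)\to(J,v,h)$ if
$$|u_\varepsilon|\to1\text{ in }L^q(\Omega),\quad J_\varepsilon\to J\text{ in }\mathcal D'(\Omega),\quad v_\varepsilon\rightharpoonup v\text{ in }L^2(\Omega),\quad h_\varepsilon\rightharpoonup h\text{ in }L^2(\mathbb R^n).$$

Let $\mathcal B_\lambda$ be the set of triples with $J$ exact, $v\in L^2(\Omega;\Lambda^1)$ and $h\in L^2(\mathbb R^n;\Lambda^2)$ closed, such that in $\Omega$
$$dv+h=\sqrt\lambda\,(2J-B)\quad\text{if }\lambda<\infty,\qquad\quad 2J=B\quad\text{if }\lambda=\infty.\tag{1.5}$$
The limit functional is
$$\mathcal F(J,v,h)=\mathbf M(J)+\tfrac12\|v\|^2_{L^2(\Omega)}+\tfrac12\|h\|^2_{L^2(\mathbb R^n)} .$$

**Theorem 2 (all fields and vortex densities).** *Let $n\ge2$ and assume (1.4).*

*(i) If $F_\varepsilon(u_\varepsilon,a_\varepsilon)\le Kg$, then along a subsequence $(u_\varepsilon,a_\varepsilon)\to(J,v,h)\in\mathcal B_\lambda$. For every open $U\subset\Omega$,*
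$$\liminf\frac1g\int_Ue_\varepsilon(u_\varepsilon,a_\varepsilon)\ge|J|_*(U)+\frac12\int_U|v|^2 .\tag{1.6}$$
*In particular, $\liminf F_\varepsilon(u_\varepsilon,a_\varepsilon)/g\ge\mathcal F(J,v,h)$. If $a_\varepsilon=0$, or if $\sup_\varepsilon\|u_\varepsilon\|_\infty<\infty$, then $J_\varepsilon\to J$ in every $Y_\gamma$.*

*(ii) For every $(J,v,h)\in\mathcal B_\lambda$ there are $(u_\varepsilon,a_\varepsilon)\to(J,v,h)$ with $|u_\varepsilon|\le1$ and $F_\varepsilon(u_\varepsilon,a_\varepsilon)/g\to\mathcal F(J,v,h)$. If $h=0$, one can take $a_\varepsilon=NA$.*

**Corollary 3.** *If $|\log\varepsilon|\ll N\ll\varepsilon^{-2}$, then both $\inf_{u,a}F_\varepsilon(u,a)$ and $\inf_uF_\varepsilon(u,NA)$ equal*
$$\Big(\frac12\int_\Omega|B|_*\,dx+o(1)\Big)\,N\log\frac1{\varepsilon\sqrt N}.$$
*Every sequence with this energy satisfies $J_\varepsilon\to B/2$ in $\mathcal D'(\Omega)$, and $g^{-1}e_\varepsilon(u_\varepsilon,a_\varepsilon)\,dx\rightharpoonup\frac12|B|_*\,dx$ as measures on $\overline\Omega$.*

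These statements are new for $n\ge4$. To our knowledge, the case $\lambda=\infty$ with a variable field is also new for $n=3$. For $n=2$, Corollary 3 needs neither the restriction $N\gtrsim\varepsilon^{-4/3}$ of [At] nor its smoothness and nondegeneracy assumptions.

### 1.4 Method and credit

For the lower bound we average the inequality $|d|\le d^2$, for winding numbers $d$, over all circles parallel to a given plane, and then apply Plancherel's theorem. The estimate on one circle is in the spirit of [Je, Sa]. The averaging resembles the Fefferman–de la Llave decomposition of Coulomb energies [FL].

The resulting bound (3.7) is a version of the product estimate of [SS2], here with a gauge field and in the whole range (1.4). It involves only derivatives along the plane. It can therefore be summed over the orthogonal planes in (1.2), and this produces the mass norm.

The upper bound is the hard part of [BJOS], where vortex lines are constructed explicitly. We instead project a Gaussian random field onto the circle. Its expected energy is governed by the lowest Landau level of the field $G$, which is $|G|_*$. The construction draws on peak sections and random holomorphic sections [Do, SZ], and on the averaged projections of [HKL]. No result from these papers is used in the proofs.

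## 2. Preliminaries

For an open set $U$ put $U_r=\{x:\operatorname{dist}(x,\mathbb R^n\setminus U)>r\}$. Let $\rho\ge0$ be an even mollifier supported in the unit ball, and $\rho_t=t^{-n}\rho(\cdot/t)$. From (1.4),
$$L\to\infty,\qquad L\le|\log\varepsilon|,\qquad \varepsilon^2g=Le^{-2L}\to0,\qquad \varepsilon g=o(N).$$

For a finite measure $J$ and an open set $U\subset\Omega$ we have
$$|J|_*(U)\le\sup\sum_\ell\sum_{k=1}^{\lfloor n/2\rfloor}\big|J(\tau_{\ell,2k-1},\tau_{\ell,2k})\big|(V_\ell).\tag{2.1}$$
The supremum is over finite families of disjoint open sets $V_\ell\subset U$ and orthonormal bases $(\tau_{\ell,k})_k$.

To see this, fix $\eta>0$. By (1.2) and compactness, there are finitely many bases such that every $G$ with $|G|=1$ satisfies $\sum_k|G(\tau_{2k-1},\tau_{2k})|\ge|G|_*-\eta$ in one of them. Partition $U$ into Borel sets according to the basis that works for $dJ/d|J|$. Approximate these sets from inside by compact sets, and enclose the compact sets in disjoint open sets. This gives (2.1).

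**Lemma 4.** *(a) For small $t>0$ there are linear operators $S_t$ that commute with $d$ and map distributional forms on $\Omega$ to smooth forms on a neighbourhood of $\overline\Omega$. As $t\to0$, $S_tv\to v$ in $L^2(\Omega)$ for every $v\in L^2(\Omega)$. For every finite measure $J$, $S_tJ\to J$ in $\mathcal D'(\Omega)$ and $\int_\Omega|S_tJ|_*\le(1+Ct)\mathbf M(J)$.*

*(b) If a finite measure $J$ is the limit in $\mathcal D'(\Omega)$ of 2-forms $dw_k$, then $J=dw$ for some $w\in L^1(\Omega)$.*

*Proof.* There are $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ and $t_0>0$ such that
$$f_{t,y}(x):=x+t(X(x)+y)\in\Omega\qquad\text{for }x\in\overline\Omega,\ |y|\le1,\ 0<t\le t_0 .$$
Indeed, in a boundary chart a large constant vector $X_\ell$ in the inward vertical direction works, and in the interior $X_0=0$ works. Take $X=\sum\varphi_\ell X_\ell$ for a subordinate partition of unity, and perform the displacements $t\varphi_\ell(x)(X_\ell+y)$ one after another.

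For small $t$, each $f_{t,y}$ is a diffeomorphism of $\mathbb R^n$ with $Df_{t,y}=I+O(t)$, and $f_{t,0}(\overline\Omega)\subset\Omega_t$. Define
$$S_t\omega=f_{t,0}^*(\rho_t*\omega)=\int\rho(y)\,f_{t,y}^*\omega\,dy .$$
Part (a) follows from the usual properties of mollification, a change of variables, and the inequality $|M^*G|_*\le\|M\|^2|G|_*$ for linear maps $M$.

For (b), the form $\rho_t*J$ is a locally uniform limit of smooth exact forms on $\Omega_t$. Its periods vanish, so it has a smooth primitive there by de Rham's theorem. Hence $S_tJ$ has a primitive that is bounded on $\Omega$.

Since $dJ=0$, the homotopy formula gives, for $0<s<t$,
$$S_tJ-S_sJ=d\int_s^t\kappa_r\,dr,\qquad \kappa_r(x)=\int\rho(y)\,J(f_{r,y}(x))\big(X(x)+y,\ Df_{r,y}(x)\,\cdot\,\big)\,dy .$$
The last integral is a convolution. The formula involves $J$ only on a compact subset of $\Omega$, so it passes from smooth forms to measures by mollification. We have $|\kappa_r|\le C(\rho_r*|J|)\circ f_{r,0}$, and hence $\|\kappa_r\|_{L^1(\Omega)}\le C\mathbf M(J)$. Letting $s\to0$ proves (b). ∎

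## 3. Compactness and lower bound

Fix an open set $U\subset\Omega$ and orthonormal vectors $\tau,\tau'$ spanning a plane $P$. For a 1-form $\omega$ write $\omega_P=(\omega(\tau),\omega(\tau'))$. Let $\chi_r$ be the uniform probability measure on the disc of radius $r$ about $0$ in $P$. Let $\Sigma(z,r)$ be the positively oriented circle of radius $r$ about $z$ in $z+P$.

For $\omega\in L^1(U)$ and a.e. $z\in U_r$ define
$$T_r\omega(z)=\frac1{2\pi}\int_{\Sigma(z,r)}\omega .$$
By Stokes' theorem and approximation,
$$T_r\omega=\frac{r^2}2\,\chi_r*\big(d\omega(\tau,\tau')\big)\quad\text{in }\mathcal D'(U_r).\tag{3.1}$$
We use the seminorm
$$[\omega]_R=\Big(\int_0^R\int_{U_r}|T_r\omega|^2\,dz\,\frac{dr}{r^3}\Big)^{1/2}.$$

**Lemma 5.** *If $\omega\in L^2(U)$, then $[\omega]_R^2\le\frac12\|\omega_P\|^2_{L^2(U)}$, and $[\omega]_R\to0$ as $R\to0$. If also $d\omega\in L^2(U)$, then $[\omega]_R\le R\,\|d\omega\|_{L^2(U)}$.*

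*Proof.* Extend $\omega$ by zero to $\mathbb R^n$. Let $\mathcal J_0,\mathcal J_1$ be the Bessel functions. We have $\int e^{-i\xi\cdot x}d\chi_r(x)=2\mathcal J_1(r|\xi_P|)/(r|\xi_P|)$. Thus (3.1), applied on $\mathbb R^n$, gives
$$|\widehat{T_r\omega}(\xi)|\le r\,|\mathcal J_1(r|\xi_P|)|\,|\widehat{\omega_P}(\xi)| .$$
The identity $(\mathcal J_0^2+\mathcal J_1^2)'(t)=-2\mathcal J_1(t)^2/t$ shows that $\int_0^\infty\mathcal J_1(t)^2\,dt/t=\frac12$. Plancherel's theorem now gives the first claim, and dominated convergence gives the second. The third follows from $\|T_r\omega\|_{L^2(U_r)}\le\frac{r^2}2\|d\omega\|_{L^2(U)}$. ∎

**Lemma 6.** *Let $u\in H^1(U;\mathbb C)$ and $a\in L^2(U)$, with $e:=e_\varepsilon(u,a)\in L^1(U)$. Put $\hat\jmath=j_au/|u|$ and $\mu=J_au(\tau,\tau')$. For $\varepsilon\le r_0<R$,*
$$\int_{r_0}^R\|\chi_r*\mu\|_{L^1(U_r)}\frac{dr}r\le[\hat\jmath+a]_R^2+C\frac\varepsilon{r_0}\int_Ue,$$
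*where $C$ depends only on $W$.*

*Proof.* Almost everywhere in $U$, using (1.1) for the last inequality,
$$|\hat\jmath|\le|d_au|,\qquad |d|u||\le|d_au|,\qquad |1-|u||\,|d_au|\le C\varepsilon e.\tag{3.2}$$
Fix $r\ge\varepsilon$. For a.e. $z\in U_r$, the restriction of $u$ to $\Sigma=\Sigma(z,r)$ is absolutely continuous, its derivative is given by $du$, and the integrals below are finite. Put
$$D=T_r(\hat\jmath+a)(z),\qquad \Theta=\varepsilon\int_\Sigma e\,d\mathcal H^1 .$$
By (3.1), $r^2\chi_r*\mu=T_r(j_au+a)$. Since $j_au=|u|\hat\jmath$, (3.2) gives
$$|r^2\chi_r*\mu(z)-D|\le C\Theta .$$

We claim that $\operatorname{dist}(D,\mathbb Z)\le C\Theta$. There are three cases.

- If $|u|\ge\frac12$ on $\Sigma$, then $\frac1{2\pi}\int_\Sigma(\hat\jmath/|u|+a)$ is the winding number of $u$. By (3.2), this integer differs from $D$ by at most $C\Theta$.
- If $|u|\le\frac34$ on $\Sigma$, the potential term gives $\Theta\ge cr/\varepsilon\ge c$.
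- Otherwise $|u|$ crosses the interval $[\frac12,\frac34]$, and $C\Theta\ge\int_\Sigma|1-|u||\,|d|u||\ge c$.

In the last two cases the claim is trivial.

Every real $D$ satisfies $|D|\le D^2+\operatorname{dist}(D,\mathbb Z)$. Hence
$$r^2|\chi_r*\mu(z)|\le|T_r(\hat\jmath+a)(z)|^2+C\varepsilon\int_{\Sigma(z,r)}e\,d\mathcal H^1 .$$
Integrate against $dz\,dr/r^3$, and use $\int_{U_r}\int_{\Sigma(z,r)}e\le2\pi r\int_Ue$. ∎

### Proof of Theorem 2(i)

**Step 1: weak limits.** By (1.1) and $\varepsilon^2g\to0$, we have $|u_\varepsilon|\to1$ in $L^q$. The sequences $v_\varepsilon$ and $h_\varepsilon$ are bounded in $L^2$. Along a subsequence they converge weakly to some $v$ and $h$, and $dh=0$. Moreover,
$$\|j_{a_\varepsilon}u_\varepsilon\|_{L^1(\Omega)}+\|da_\varepsilon\|_{L^2(\Omega)}\le C(N+\sqrt g).\tag{3.3}$$

**Step 2: the averaged vorticity.** Fix $U$ and $P$ as above. Put
$$R=N^{-1/2},\qquad r_0=\varepsilon L,\qquad L'=\log(R/r_0)=L-\log L .$$
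With $\mu_\varepsilon=J_\varepsilon(\tau,\tau')$, define
$$\nu_\varepsilon=\frac1{L'}\int_{r_0}^R1_{U_r}\,(\chi_r*\mu_\varepsilon)\,\frac{dr}r .$$
By (3.3), $R\|da_\varepsilon\|_{L^2(\Omega)}\le C(\sqrt N+\sqrt L)=o(\sqrt g)$. Since $R\to0$, Lemma 5 gives
$$\Big[v_\varepsilon+\frac{a_\varepsilon}{\sqrt g}\Big]_R\le[v_\varepsilon-v]_R+[v]_R+\frac{[a_\varepsilon]_R}{\sqrt g}\le\frac1{\sqrt2}\|(v_\varepsilon-v)_P\|_{L^2(U)}+o(1).$$
Apply Lemma 6 and divide by $NL'=(1+o(1))g$. Since $\varepsilon/r_0=1/L\to0$, we obtain
$$\|\nu_\varepsilon\|_{L^1(U)}\le\frac12\|(v_\varepsilon-v)_P\|^2_{L^2(U)}+o(1).\tag{3.4}$$

Let $\phi\in C_c^\infty(U)$. For small $\varepsilon$ its support lies in $U_R$, and
$$\langle\mu_\varepsilon-\nu_\varepsilon,\phi\rangle=\frac1{L'}\int_{r_0}^R\big\langle\mu_\varepsilon,\ \phi-\chi_r*(1_{U_r}\phi)\big\rangle\frac{dr}r .\tag{3.5}$$
Here $1_{U_r}\phi=\phi$ and $\|\phi-\chi_r*\phi\|_{C^1}\le C_\phi r$. By (3.3), the right side is bounded by $C_\phi R(N+\sqrt g)/(NL')$, which tends to $0$. Therefore
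$$\mu_\varepsilon-\nu_\varepsilon\to0\quad\text{in }\mathcal D'(U).\tag{3.6}$$

**Step 3: compactness and the constraint.** Apply (3.4) and (3.6) with $U=\Omega$ to each coordinate plane. Along a further subsequence, $J_\varepsilon$ converges in $\mathcal D'(\Omega)$ to a finite measure $J$. It is exact by Lemma 4(b).

The definitions give
$$d(|u_\varepsilon|v_\varepsilon)+h_\varepsilon=\sqrt{N/L}\,(2J_\varepsilon-B).$$
By Hölder's inequality, $|u_\varepsilon|v_\varepsilon\rightharpoonup v$ in $L^{2q/(q+2)}$. Passing to the limit proves (1.5).

**Step 4: the mass bound.** By (3.4) and (3.6), for every $U$ and $P$,
$$|J(\tau,\tau')|(U)\le\liminf\frac12\int_U|(v_\varepsilon-v)_P|^2 .\tag{3.7}$$
The planes $P_k=\operatorname{span}(\tau_{2k-1},\tau_{2k})$ of an orthonormal basis are mutually orthogonal, so $\sum_k|\omega_{P_k}|^2\le|\omega|^2$. Summing (3.7) over the planes and sets in (2.1) gives
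$$|J|_*(U)\le\liminf\frac12\int_U|v_\varepsilon-v|^2=\liminf\frac12\int_U|v_\varepsilon|^2-\frac12\int_U|v|^2 .$$
Since $\frac12|v_\varepsilon|^2\le e_\varepsilon(u_\varepsilon,a_\varepsilon)/g$, this proves (1.6). The bound for $F_\varepsilon$ follows by weak lower semicontinuity of $\|h_\varepsilon\|_{L^2}$.

**Step 5: convergence in $Y_\gamma$.** If $a=0$ or $u$ is bounded, the product rule gives
$$J_au=\operatorname{Re}(d_au)\wedge\operatorname{Im}(d_au)+\tfrac12(1-|u|^2)\,da .$$
If $a_\varepsilon=0$, the last term vanishes. If the $u_\varepsilon$ are uniformly bounded, its $L^1$ norm is at most $C\varepsilon\sqrt g\,(N+\sqrt g)\le Cg$. In both cases $\|\mu_\varepsilon\|_{L^1(\Omega)}\le CL$.

Take $U=\Omega$. Formula (3.5) now holds for every $\gamma$-Hölder $\phi$ vanishing outside $\Omega$. For such $\phi$,
$$\|\phi-\chi_r*(1_{\Omega_r}\phi)\|_\infty\le2r^\gamma\|\phi\|_{C^{0,\gamma}} .$$
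Hence $\|\mu_\varepsilon-\nu_\varepsilon\|_{Y_\gamma}\le C_\gamma R^\gamma\to0$. The $\nu_\varepsilon$ are bounded in $L^1$ and converge to $J(\tau,\tau')$ in $\mathcal D'(\Omega)$. By the Arzelà–Ascoli theorem they converge in $Y_\gamma$. ∎

## 4. Random test functions

The first lemma turns a map into the unit sphere of a Hilbert space into a scalar test function.

**Lemma 7.** *Let $\mathcal H$ be a separable complex Hilbert space, let $b$ be a smooth real 1-form on $\overline\Omega$, and let $\Phi\in C^1(\overline\Omega;\mathcal H)$ satisfy $\|\Phi(x)\|=1$ for all $x$. Put*
$$\Lambda=\int_\Omega\|d_b\Phi\|^2,\qquad \|d_b\Phi\|^2=\sum_{k=1}^n\|\partial_k\Phi-ib_k\Phi\|^2 .$$
*For all $\delta,\eta\in(0,1)$ there is $u\in H^1(\Omega;\mathbb C)$ with $|u|\le1$ and*
$$\int_\Omega e_\varepsilon(u,b)\le(1+\eta)\Big(\frac\Lambda2\Big(\log\frac1\delta+2\Big)+C\frac{\delta^2}{\varepsilon^2}\Big),\qquad \|d_bu\|_{L^1(\Omega)}\le\frac C\eta\sqrt\Lambda .$$
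*The constant $C$ depends only on $|\Omega|$ and $W$.*

*Proof.* Let $\Phi_m$ be the coordinates of $\Phi$ in an orthonormal basis of $\mathcal H$. Let $Z_m$ be independent standard complex Gaussian variables, so that $\mathbb E|Z_m|^2=1$. The series $s=\sum_mZ_m\Phi_m$ converges in mean square in $H^1(\Omega)$. Put
$$u=\frac{s}{\max(|s|,\delta)} .$$
Then $u\in H^1$ and $|u|\le1$. Almost surely the set $\{|s|=\delta\}$ is Lebesgue null, and
$$d_bu=iu\operatorname{Im}\frac{d_bs}{s}\quad\text{on }\{|s|>\delta\},\qquad d_bu=\frac{d_bs}\delta\quad\text{on }\{|s|<\delta\}.$$

We compute expectations at a fixed point $x$. The vector $(s,d_bs)$ is a centred, circularly symmetric complex Gaussian vector with $\mathbb E|s|^2=1$ and $\mathbb E|d_bs|^2=\|d_b\Phi\|^2$. Write
$$d_bs=\kappa s+\zeta,\qquad \kappa=\mathbb E[\bar s\,d_bs]\in\mathbb C^n .$$
Then $\zeta$ is circularly symmetric and independent of $s$, and $|\kappa|^2+\mathbb E|\zeta|^2=\|d_b\Phi\|^2$.

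Circular symmetry gives $\mathbb E|\operatorname{Im}(\zeta/z)|^2=\mathbb E|\zeta|^2/(2|z|^2)$ for every $z\ne0$. Consequently
$$\mathbb E\big[|d_bu|^2\,\big|\,s\big]\le|\kappa|^2+\mathbb E|\zeta|^2\Big(\frac{1_{\{|s|>\delta\}}}{2|s|^2}+\frac{1_{\{|s|<\delta\}}}{\delta^2}\Big).$$
The variable $|s|^2$ is exponential with mean $1$. The expression in parentheses therefore has expectation
$$\frac12\int_{\delta^2}^\infty\frac{e^{-t}}t\,dt+\frac{1-e^{-\delta^2}}{\delta^2}\le\log\frac1\delta+2 .$$
Thus $\mathbb E|d_bu|^2\le(\log\frac1\delta+2)\|d_b\Phi\|^2$.

Next, $|d_bu|\le|\kappa|+|\zeta|/|s|$ and $\mathbb E|s|^{-1}=\sqrt\pi$, so $\mathbb E|d_bu|\le3\|d_b\Phi\|$. Finally, $W(u)=0$ unless $|s|<\delta$, so $\mathbb E\,W(u)\le\delta^2\max_{|z|\le1}W(z)$.

Integrating over $\Omega$ gives
$$\mathbb E\int_\Omega e_\varepsilon(u,b)\le m_1:=\frac\Lambda2\Big(\log\frac1\delta+2\Big)+C\frac{\delta^2}{\varepsilon^2},\qquad \mathbb E\|d_bu\|_{L^1}\le m_2:=3\sqrt{|\Omega|\Lambda}.$$
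By Markov's inequality, the energy exceeds $(1+\eta)m_1$ with probability at most $1/(1+\eta)$. The $L^1$ norm exceeds $3m_2/\eta$ with probability at most $\eta/3$. These two probabilities sum to less than $1$, so some realization satisfies both bounds. ∎

We now construct $\Phi$ from magnetic coherent states.

**Lemma 8.** *Let $\Omega\Subset\Omega'$, and let $b_\varepsilon$ be smooth real 1-forms on $\Omega'$ with $G_\varepsilon:=db_\varepsilon/N\to G$ in $L^2(\Omega')$. There are maps $\Phi_\varepsilon$ as in Lemma 7 such that*
$$\limsup\frac1N\int_\Omega\|d_{b_\varepsilon}\Phi_\varepsilon\|^2\le\int_\Omega|G|_* .$$

*Proof.* By a diagonal argument, it suffices to prove the bound up to an arbitrary error $\eta>0$.

**Step 1: constant fields.** For a 2-covector $G_0$ and a real $\psi\in C_c^\infty(\mathbb R^n)$ with $\int\psi^2=1$, put
$$Q(\psi,G_0)=\int_{\mathbb R^n}|\nabla\psi|^2+\frac14|G_0(z,\cdot)|^2\psi^2\,dz .$$
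In the coordinates of (1.2), $|G_0(z,\cdot)|^2=\sum_k\sigma_k^2(z_{2k-1}^2+z_{2k}^2)$.

In one variable, the normalized Gaussian proportional to $e^{-\alpha z^2/4}$ satisfies
$$\int\psi'^2+\frac{\sigma^2z^2}4\psi^2=\frac\alpha4+\frac{\sigma^2}{4\alpha}.$$
The infimum over $\alpha>0$ is $\sigma/2$, also when $\sigma=0$. Taking products and truncating shows that $\inf_\psi Q(\psi,G_0)\le\sum_k\sigma_k=|G_0|_*$.

Choose a sequence $(\psi_\ell)$ that is dense among the admissible $\psi$ for the norm $\|\nabla\psi\|_{L^2}+\|(1+|z|)\psi\|_{L^2}$. Then $\inf_\ell Q(\psi_\ell,G_0)\le|G_0|_*$ for every $G_0$.

**Step 2: a partition of unity.** Each function $Q(\psi_\ell,G(x))$ is integrable on $\Omega$, because $G\in L^2$. By dominated convergence there are an integer $I$ and a Borel partition $V_1,\dots,V_I$ of $\mathbb R^n$ with
$$\sum_{\ell\le I}\int_{\Omega\cap V_\ell}Q(\psi_\ell,G)<\int_\Omega|G|_*+\eta .$$
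Put $p_\ell=\rho_t*1_{V_\ell}$ and $\theta_\ell=p_\ell/(\sum_mp_m^2)^{1/2}$. These functions are smooth, $\sum_\ell\theta_\ell^2=1$, and $\theta_\ell\to1_{V_\ell}$ a.e. as $t\to0$. Fix $t$ so small that
$$\sum_\ell\int_\Omega\theta_\ell^2\,Q(\psi_\ell,G)<\int_\Omega|G|_*+\eta.\tag{4.1}$$

**Step 3: the map.** Let $\mathcal H=L^2(\mathbb R^n;\mathbb C^I)$ and define
$$\Phi_\varepsilon(x)_\ell(y)=\theta_\ell(x)\,N^{n/4}\,\psi_\ell\big(\sqrt N(x-y)\big)\,e^{i\vartheta(x,y)},\qquad \vartheta(x,y)=\int_{[y,x]}b_\varepsilon .$$
For large $N$ and $x$ near $\overline\Omega$, the segment $[y,x]$ lies in $\Omega'$ whenever the amplitude is nonzero. Thus $\Phi_\varepsilon$ is well defined and smooth, and $\|\Phi_\varepsilon(x)\|=1$.

Differentiating the line integral gives
$$d_x\vartheta(x,y)-b_\varepsilon(x)=-\int_0^1t\;db_\varepsilon\big(y+t(x-y)\big)(x-y,\cdot)\,dt .$$
The amplitudes are real and $\int\psi_\ell\nabla\psi_\ell=0$, so all cross terms in $\|d_{b_\varepsilon}\Phi_\varepsilon\|^2$ vanish. The substitution $z=\sqrt N(x-y)$ yields
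$$\frac{\|d_{b_\varepsilon}\Phi_\varepsilon(x)\|^2}N=\frac1N\sum_\ell|d\theta_\ell(x)|^2+\sum_\ell\theta_\ell(x)^2\int\Big(|\nabla\psi_\ell|^2+\big|K_{\varepsilon,z}(x)(z,\cdot)\big|^2\psi_\ell^2\Big)dz,$$
where
$$K_{\varepsilon,z}(x)=\int_0^1t\,G_\varepsilon\Big(x-\frac{(1-t)z}{\sqrt N}\Big)dt .$$
By continuity of translations, $K_{\varepsilon,z}\to\frac12G$ in $L^2(\Omega)$, uniformly for $z$ in bounded sets. Hence $N^{-1}\int_\Omega\|d_{b_\varepsilon}\Phi_\varepsilon\|^2$ converges to the left side of (4.1). ∎

**Proposition 9.** *Under the hypotheses of Lemma 8, there are $u_\varepsilon\in H^1(\Omega;\mathbb C)$ with $|u_\varepsilon|\le1$ and*
$$\limsup\frac1g\int_\Omega e_\varepsilon(u_\varepsilon,b_\varepsilon)\le\frac12\int_\Omega|G|_*,\qquad \|d_{b_\varepsilon}u_\varepsilon\|_{L^1(\Omega)}=o\big(\min\{N,\sqrt g\}\big).$$

*Proof.* Apply Lemma 7 to $\Phi_\varepsilon$ with $\delta=\varepsilon\sqrt N$ and $\eta=\min\{N,L\}^{-1/4}$. Then $\log(1/\delta)=L$ and $\delta^2/\varepsilon^2=N=o(g)$, which gives the first bound. The $L^1$ norm is at most $C\sqrt N\min\{N,L\}^{1/4}$, whereas $\min\{N,\sqrt g\}=\sqrt N\min\{N,L\}^{1/2}$. ∎

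## 5. Proof of Theorem 2(ii)

Let $(J,v,h)\in\mathcal B_\lambda$. Since $h\in L^2(\mathbb R^n)$ is closed, $h=d\beta$ for some $\beta\in H^1_{\rm loc}(\mathbb R^n)$. Explicitly, one can prescribe $\partial_k\beta_l=\sum_m\partial_k\partial_m\Delta^{-1}h_{ml}\in L^2$. Take $\beta=0$ if $h=0$. Set
$$a_\varepsilon=NA+\sqrt g\,\beta,$$
so that $h_\varepsilon=h$.

Call a pair $(J',v')$ *regular* if $J'\in L^2(\Omega')$ for some $\Omega'\Supset\Omega$, and there are real 1-forms $b_\varepsilon\in H^1(\Omega')$ with
$$\frac{db_\varepsilon}N\to2J'\ \text{ in }L^2(\Omega'),\qquad w_\varepsilon:=\frac{b_\varepsilon-a_\varepsilon}{\sqrt g}\to v'\ \text{ in }L^2(\Omega).$$
Changing $b_\varepsilon$ by at most $1$ in $H^1(\Omega')$, we may assume that it is smooth.

**Step 1: recovery of a regular pair.** Take $u=u_\varepsilon$ from Proposition 9 with $G=2J'$. We drop the index $\varepsilon$ from $u$, $a$ and $b$.

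The forms $j_bu/\sqrt g$ and $j_bu/(|u|\sqrt g)$ are bounded in $L^2$ and tend to $0$ in $L^1$. They therefore tend weakly to $0$ in $L^2$. By (1.1), $\|1-|u|\|_{L^2}\le C\varepsilon\sqrt g\to0$.

Since $d_au=d_bu+i\sqrt g\,w_\varepsilon u$, we have
$$v_\varepsilon=\frac{j_bu}{|u|\sqrt g}+|u|\,w_\varepsilon\rightharpoonup v'\quad\text{in }L^2(\Omega)$$
and
$$\frac1g\int_\Omega e_\varepsilon(u,a)=\frac1g\int_\Omega e_\varepsilon(u,b)+\int_\Omega w_\varepsilon\cdot\frac{j_bu}{\sqrt g}+\frac12\int_\Omega|u|^2|w_\varepsilon|^2 .$$
The middle term tends to $0$. Hence $\limsup F_\varepsilon(u,a)/g\le\mathcal F(J',v',h)$.

Finally,
$$j_au+a-b=j_bu-\sqrt g\,(1-|u|^2)\,w_\varepsilon .$$
The right side has $L^1$ norm at most $o(N)+C\varepsilon g=o(N)$. Applying $d$ and dividing by $2N$ gives $J_\varepsilon\to J'$ in $\mathcal D'(\Omega)$.

**Step 2: approximation by regular pairs.** For small $t>0$ we define a regular pair $(J^t,v^t)$, using the operators of Lemma 4. The set $\Omega'$ is a sufficiently small neighbourhood of $\overline\Omega$, depending on $t$. Recall that $N/\sqrt g\to\sqrt\lambda$.

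*Case $\lambda=\infty$.* Take
$$b_\varepsilon=NA+\sqrt g\,S_t(v+\beta),\qquad J^t=B/2,\qquad v^t=S_t(v+\beta)-\beta .$$

*Case $0<\lambda<\infty$.* The form $w=v+\beta+\sqrt\lambda A\in L^2(\Omega)$ satisfies $dw=2\sqrt\lambda\,J$ by (1.5). Take
$$b_\varepsilon=\sqrt g\,S_tw,\qquad J^t=S_tJ,\qquad v^t=S_tw-\beta-\sqrt\lambda A .$$

*Case $\lambda=0$.* Write $J=dw$. By (1.5), $d(v+\beta)=0$ in $\Omega$, so $S_t(v+\beta)$ is closed. Take
$$b_\varepsilon=2N\,S_tw+\sqrt g\,S_t(v+\beta),\qquad J^t=S_tJ,\qquad v^t=S_t(v+\beta)-\beta .$$

In each case Lemma 4 shows that, as $t\to0$,
$$v^t\to v\text{ in }L^2(\Omega),\qquad J^t\to J\text{ in }\mathcal D'(\Omega),\qquad \limsup\mathbf M(J^t)\le\mathbf M(J).$$

**Step 3: diagonalization.** Fix countable families of smooth compactly supported 1-forms and 2-forms that are dense in $C_0(\Omega)$. Apply Step 1 to $(J^t,v^t)$, and let $t=t_\varepsilon\to0$ slowly enough. We obtain $u_\varepsilon$ with $|u_\varepsilon|\le1$ and
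$$\limsup F_\varepsilon(u_\varepsilon,a_\varepsilon)/g\le\mathcal F(J,v,h),$$
such that $J_\varepsilon\to J$ and $v_\varepsilon\to v$ when tested against these families.

By part (i), every subsequence has a further subsequence converging to some triple. That triple must be $(J,v,h)$, so the whole sequence converges. The lower bound in (i) then gives $F_\varepsilon(u_\varepsilon,a_\varepsilon)/g\to\mathcal F(J,v,h)$. ∎

## 6. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* On the interval $[1,e^{-1}\varepsilon^{-2}]$, the function $N\mapsto N\log\frac1{\varepsilon\sqrt N}$ increases from $|\log\varepsilon|$ to $\varepsilon^{-2}/(2e)$. For small $\varepsilon$ we can therefore choose $N$ in this interval with $g=NL=g_\varepsilon$. Since $\frac12\le L\le|\log\varepsilon|$, we have $1\ll N\ll\varepsilon^{-2}$.

In regimes $(S_1)$ and $(S_2)$ we have $N\le2|\log\varepsilon|^2$, so $L/|\log\varepsilon|\to1$. It follows that $N/L=g/L^2$ tends to $0$, $1$ and $\infty$ in regimes $(S_1)$, $(S_2)$ and $(S_3)$ respectively.

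Apply Theorem 2 with $A=0$, $a_\varepsilon=0$ and $h=0$. Then $F_\varepsilon=E_\varepsilon$, and (1.5) is the constraint defining $\mathcal A_k$. Also $ju_\varepsilon/\sqrt g=|u_\varepsilon|v_\varepsilon\rightharpoonup v$ in $L^{2q/(q+2)}$. Both parts of Theorem 1 follow once we check the last convergence in (1.3). We have
$$\frac{|\log\varepsilon|}{g}Ju_\varepsilon=\frac{|\log\varepsilon|}L\,J_\varepsilon,\qquad J_\varepsilon\to J\text{ in }Y_\gamma .$$
This settles $(S_1)$ and $(S_2)$.

In $(S_3)$ we have $J=0$. Along the indices with $g\le1/\varepsilon$, the ratio $|\log\varepsilon|/L$ is bounded, which suffices. For the remaining indices, let $\phi$ vanish outside $\Omega$ and satisfy $\|\phi\|_{C^{0,\gamma}}\le1$. Put $\phi_r=\rho_r*(1_{\Omega_{2r}}\phi)$. Then
$$|\langle Ju_\varepsilon,\phi\rangle|\le\|Ju_\varepsilon\|_{L^1}\|\phi-\phi_r\|_\infty+C\|ju_\varepsilon\|_{L^1}\|\nabla\phi_r\|_\infty\le C\Big(g\,r^\gamma+\frac{\sqrt g}r\Big).$$
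Take $r=g^{-1/4}$. Since $g>1/\varepsilon$,
$$\frac{|\log\varepsilon|}g\|Ju_\varepsilon\|_{Y_\gamma}\le C|\log\varepsilon|\,\varepsilon^{\gamma/4}\to0 .\qquad∎$$

*Proof of Corollary 3.* Since $L\le|\log\varepsilon|\ll N$, we have $\lambda=\infty$. On $\mathcal B_\infty$, the functional $\mathcal F$ has the unique minimizer $(B/2,0,0)$, with value $\frac12\int_\Omega|B|_*$. By Theorem 2(ii), it has a recovery sequence with $a_\varepsilon=NA$. Together with Theorem 2(i), this gives both energy asymptotics.

It also shows that every sequence with this energy converges to $(B/2,0,0)$. By (1.6), the measures $g^{-1}e_\varepsilon\,dx$ then have lower limit at least $\frac12\int_U|B|_*$ on every open $U\subset\Omega$. Their total masses have upper limit at most $\frac12\int_\Omega|B|_*$. The portmanteau theorem gives the weak convergence. ∎

## References

[ABO] G. Alberti, S. Baldo, G. Orlandi, *Variational convergence for functionals of Ginzburg–Landau type*, Indiana Univ. Math. J. 54 (2005).

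[At] K. Attar, *Energy and vorticity of the Ginzburg–Landau model with variable magnetic field*, arXiv:1411.5479.

[BJOS] S. Baldo, R. L. Jerrard, G. Orlandi, H. M. Soner, *Convergence of Ginzburg–Landau functionals in 3-d superconductivity*, Arch. Ration. Mech. Anal. 205 (2012); arXiv:1102.4650. Numbering follows the arXiv version.

[Do] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FL] C. Fefferman, R. de la Llave, *Relativistic stability of matter I*, Rev. Mat. Iberoamericana 2 (1986).

[HKL] R. Hardt, D. Kinderlehrer, F.-H. Lin, *Existence and partial regularity of static liquid crystal configurations*, Comm. Math. Phys. 105 (1986).

[Je] R. L. Jerrard, *Lower bounds for generalized Ginzburg–Landau functionals*, SIAM J. Math. Anal. 30 (1999).

[JS1] R. L. Jerrard, H. M. Soner, *The Jacobian and the Ginzburg–Landau energy*, Calc. Var. Partial Differential Equations 14 (2002).

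[JS2] R. L. Jerrard, H. M. Soner, *Limiting behavior of the Ginzburg–Landau functional*, J. Funct. Anal. 192 (2002).

[Ka] A. Kachmar, *The ground state energy of the three dimensional Ginzburg–Landau model in the mixed phase*, J. Funct. Anal. 261 (2011); arXiv:1010.1896.

[Ro] C. Román, *3D vortex approximation construction and ε-level estimates for the Ginzburg–Landau functional*, arXiv:1712.07604.

[RSS] C. Román, E. Sandier, S. Serfaty, *Vortex lines interaction in the three-dimensional magnetic Ginzburg–Landau model*, arXiv:2510.14910.

[Sa] E. Sandier, *Lower bounds for the energy of unit vector fields and applications*, J. Funct. Anal. 152 (1998).

[SS1] E. Sandier, S. Serfaty, *On the energy of type-II superconductors in the mixed phase*, Rev. Math. Phys. 12 (2000).

[SS2] E. Sandier, S. Serfaty, *A product-estimate for Ginzburg–Landau and corollaries*, J. Funct. Anal. 211 (2004).

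[SS3] E. Sandier, S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser, 2007.

[SZ] B. Shiffman, S. Zelditch, *Distribution of zeros of random and quantum chaotic sections of positive line bundles*, Comm. Math. Phys. 200 (1999).
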